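\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\Ptop}{P_{\mathrm{top}}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
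\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title[A smooth closing lemma in positive entropy]
{A smooth closing lemma in positive entropy: horseshoes and equilibrium
states of generic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, for a $C^r$-generic diffeomorphism or local
diffeomorphism of a compact manifold of any dimension,
$2\le r\le\infty$, every ergodic measure with positive entropy is
approximated by horseshoes, in entropy and in the weak$^*$ topology.
Zero Lyapunov exponents are allowed and no dominated splitting is
assumed. It follows that the entropy of a generic map, and the pressure
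of potentials with small oscillation, are exhausted by uniformly
hyperbolic sets. For generic volume-preserving or symplectic
diffeomorphisms we also prove that almost every point with a positive
exponent is accumulated by periodic points.
\end{abstract}

\maketitle

\section{Introduction}

Equilibrium states of uniformly hyperbolic sets have been well
understood since the work of Sinai, Ruelle and Bowen (see \cite{Bo75}).
The main link between that theory and general smooth dynamics is a
theorem of Katok \cite{Ka80,KM95}: an ergodic measure of a $C^2$
diffeomorphism with positive entropy and \emph{no zero Lyapunov
exponent} is approximated by horseshoes of nearly the same entropy. See
\cite{ACW21} for a version in any dimension and \cite{Ch99} for
non-invertible maps.

Progress on equilibrium states beyond uniform hyperbolicity has
therefore relied, to a large extent, on hypotheses that exclude zero
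exponents. Varandas and Viana \cite{VV10}, following Oliveira and Viana
\cite{OV08}, consider local homeomorphisms with enough contracting
inverse branches, and potentials of small oscillation. They show that
the ergodic equilibrium states are expanding and finite in number. They
also prove statistical stability, assuming that the pressure varies
continuously, and suggest that this continuity may be very general. For
later developments see Castro, Varandas \cite{CV13} and Ramos, Viana
\cite{RV17}. For surface diffeomorphisms, positive entropy already
excludes zero exponents, a fact that underlies the work of Sarig
\cite{Sa13} and Buzzi, Crovisier, Sarig \cite{BCS22}.

Without such hypotheses the link is broken. Herman \cite{He81}
constructed a minimal analytic diffeomorphism with positive entropy.
Recently, Lin and Tian \cite{LT26} realized prescribed entropy
functions on isolated minimal sets of $C^\infty$ diffeomorphisms, in
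every dimension larger than two. One would like to know that such
behavior is exceptional. This is a closing problem, because periodic
orbits must be produced where Pesin theory provides none.

In the $C^1$ topology one has the closing lemmas of Pugh \cite{Pu67}
and Ma\~n\'e \cite{Ma82}, and Crovisier \cite{Cr10} proved that a
generic diffeomorphism is Morse--Smale or has a horseshoe. Closing in
higher regularity is Smale's tenth problem \cite{Sm98}. It was solved
for area-preserving surface maps by Asaoka, Irie \cite{AI16},
Cristofaro-Gardiner, Prasad, Zhang \cite{CPZ21} and Edtmair, Hutchings
\cite{EH21}, and for partially hyperbolic diffeomorphisms with
one-dimensional center by Gan, Shi \cite{GS20}. Non-hyperbolic measures
were approximated by horseshoes by D\'iaz, Gelfert, Santiago
\cite{DGS20} and Yang, Zhang \cite{YZ20}, again for certain systems
with one-dimensional center. To our knowledge it was not known, for
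$r\ge2$ and in dimension three or more, whether a $C^r$-generic
diffeomorphism with positive entropy has a periodic point.

Here we prove that the conclusion of Katok's theorem holds for
\emph{all} ergodic measures with positive entropy of a $C^r$-generic
local diffeomorphism, in every dimension and for $2\le r\le\infty$.
In particular, a generic diffeomorphism has either zero entropy or a
transverse homoclinic orbit, and it satisfies Katok's intermediate
entropy conjecture. The method also applies to conservative maps. It
gives the $C^\infty$-generic density of periodic points for partially
hyperbolic volume-preserving or symplectic diffeomorphisms, whatever
the dimension of the center.

The idea is to use entropy to control the neutral directions. A
recurrent orbit misses its starting point by a small amount, and the
neutral component of this error is not corrected by shadowing. However,
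positive entropy provides exponentially many orbit segments with almost
the same endpoints as a typical one. We first compose the map with a
random diffeomorphism having independent fluctuations at all small
scales. We show that, almost surely, wherever such segments are abundant
there is also a segment that cancels any prescribed small error, up to a
much smaller one. Repeating this over longer and longer time windows
makes the error exponentially small, while the loss of hyperbolicity
remains subexponential. One more perturbation, supported in a single
ball, then creates a horseshoe. Finally, a Baire argument shows that,
for a generic map, the measure under consideration survives the random
perturbation.

Several ingredients have precedents. Using the hyperbolic itinerary to
drive a central coordinate is the principle behind the blenders of
Bonatti, D\'iaz \cite{BD96}. Infinite-dimensional random perturbations
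were used by Tsujii \cite{Ts05} and Kaloshin, Hunt \cite{KH07}, and our
resampling argument is inspired by sprinkling in percolation theory
\cite{GM90}. The charts and the counting of orbits follow \cite{KM95}.

The results are stated in Section~\ref{s.statements}, and
Section~\ref{s.prelim} collects some tools. The random perturbation is
studied in Section~\ref{s.random} and used in Section~\ref{s.loops} to
construct almost closed orbits. These are closed in
Section~\ref{s.closing}. Section~\ref{s.generic} contains the Baire
argument and the proofs of the corollaries.

\section{Statement of the results}\label{s.statements}

\subsection{Setting}

Let $M$ be a compact connected smooth manifold without boundary, of
dimension $d$. We embed it in $\R^{2d}$ and use the induced Riemannian
metric. The distance between two probability measures is the supremum
of $|\int\varphi\,d\mu-\int\varphi\,d\nu|$ over $1$-Lipschitz functions
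$\varphi$. For $r\in\{2,3,\dots,\infty\}$ we consider three Baire
spaces, with the $C^r$ topology:
\begin{itemize}
\item $\cE^r$, the $C^r$ local diffeomorphisms of $M$, among which the
diffeomorphisms form an open set;
\item $\cE^r_{\rm vol}$, the $C^r$ diffeomorphisms preserving a given
smooth volume form, $d\ge2$;
\item $\cE^r_{\rm sym}$, the $C^r$ diffeomorphisms preserving a given
smooth symplectic form.
\end{itemize}
A diffeomorphism is \emph{admissible} if it is $C^\infty$ and, in the
last two cases, preserves the given form.

The natural extension $\hat f$ of $f$ is the shift on the space of
orbits $\hat x=(x_t)_{t\in\Z}$, $f(x_t)=x_{t+1}$. Suppose that $\Sigma$
is a compact $\hat f^n$-invariant set, that $\hat f^n\mid\Sigma$ is
conjugate to the full shift on $k\ge2$ symbols, and that $Df^n$ is
uniformly hyperbolic over $\Sigma$ (the stable bundle may be trivial).
Then we call $\Lambda=\{x_t:\hat x\in\Sigma,\ t\in\Z\}$ a
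\emph{horseshoe}. Its topological entropy is $\frac1n\log k$.
Horseshoes persist: every $C^1$-close map has a horseshoe with the same
$n$ and $k$, whose orbits are uniformly close to the corresponding
orbits in $\Sigma$. See \cite[Section~15]{Ru89}.

Let $\mu$ be an $f$-invariant probability. A horseshoe, of $f$ or of
another map, \emph{$\ga$-approximates} $(f,\mu)$ if its entropy is
larger than $h_\mu(f)-\ga$ and all its invariant probabilities are at
distance less than $\ga$ from $\mu$.

\subsection{Approximation by horseshoes}

\begin{maintheorem}\label{t.main}
Let $2\le r\le\infty$. There is a residual subset $\cR$ of $\cE^r$ such
that, for every $f\in\cR$, every ergodic measure $\mu$ with
$h_\mu(f)>0$ and every $\ga>0$, some horseshoe of $f$
$\ga$-approximates $(f,\mu)$. The same holds in $\cE^r_{\rm vol}$.
\end{maintheorem}

\begin{maincorollary}\label{c.entropy}
Let $f\in\cR$ have positive topological entropy. Then:
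\begin{enumerate}
\item $\htop(f)$ is the supremum of the entropies of the horseshoes of
$f$; in particular, if $f$ is a diffeomorphism then it has a transverse
homoclinic orbit;
\item every number in $[0,\htop(f))$ is the entropy of an ergodic
measure;
\item the number $p_n$ of hyperbolic fixed points of $f^n$ satisfies
$\limsup_n\frac1n\log p_n\ge\htop(f)$.
\end{enumerate}
\end{maincorollary}

\subsection{Equilibrium states}

The pressure $\Ptop(f,\phi)$ of a continuous potential $\phi$ is the
supremum of $h_\mu(f)+\int\phi\,d\mu$ over invariant probabilities, and
an \emph{equilibrium state} is a measure that attains it. We assume
\begin{itemize}
\item[(P)] $\Ptop(f,\phi)>\sup\{\int\phi\,d\nu:\nu\text{ is
$f$-invariant}\}$.
\end{itemize}
This holds whenever $\sup\phi-\inf\phi<\htop(f)$.

\begin{maincorollary}\label{c.pressure}
Let $f\in\cR$ and let $\phi$ satisfy {\rm(P)}. Then $\Ptop(f,\phi)$ is
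the supremum of $\Ptop(f\mid\Lambda,\phi)$ over the horseshoes
$\Lambda$ of $f$, and the pressure is lower semicontinuous at
$(f,\phi)$ in the $C^1\times C^0$ topology. Moreover, let $\mu$ be an
ergodic equilibrium state and let $(f_i,\phi_i)\to(f,\phi)$ in that
topology. Then, for large $i$, there are horseshoes $\Lambda_i$ of
$f_i$ whose equilibrium states converge to $\mu$, with
$\liminf_i\Ptop(f_i\mid\Lambda_i,\phi_i)\ge\Ptop(f,\phi)$.
\end{maincorollary}

\subsection{Closing}

\begin{maintheorem}\label{t.conservative}
Let $2\le r\le\infty$. For every $f$ in a residual subset of
$\cE^r_{\rm vol}$ or of $\cE^r_{\rm sym}$, every ergodic measure with
positive entropy is a weak$^*$ limit of periodic measures. Moreover,
Lebesgue almost every point with a positive Lyapunov exponent lies in
the closure of the set of periodic points. In particular, if $f$ is
partially hyperbolic then its periodic points are dense in $M$.
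\end{maintheorem}

All these results are derived from the following closing lemma. A
periodic orbit is \emph{non-degenerate} if $1$ is not one of its
eigenvalues.

\begin{maintheorem}\label{t.closing}
Let $2\le r<\infty$, let $f$ belong to one of the three spaces, and let
$\mathcal V$ be a $C^r$ neighborhood of the identity. There is a random
diffeomorphism $\Psi_\om\in\mathcal V$, a $C^r$ limit of admissible
diffeomorphisms, such that almost surely $g=f\circ\Psi_\om$ has the
following property. For every ergodic measure $\mu$ of $g$ with
positive entropy and every $\ga>0$, there are admissible $\psi$,
arbitrarily $C^r$-close to the identity, such that $g\circ\psi$ has
\begin{enumerate}
\item a horseshoe that $\ga$-approximates $(g,\mu)$, in the general and
volume-preserving cases;
\item a non-degenerate periodic orbit whose invariant probability is at
distance less than $\ga$ from $\mu$, in the symplectic case.
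\end{enumerate}
\end{maintheorem}

\subsection{Examples}

\begin{example}
The product of an Anosov diffeomorphism with an irrational rotation has
positive entropy and no periodic points, and so does the map in
\cite{He81}. Thus Theorem~\ref{t.main} cannot hold for every map.
\end{example}

\begin{example}
A local diffeomorphism with $q\ge2$ preimages at each point has entropy
at least $\log q$. So, for a generic one, Corollary~\ref{c.pressure}
applies to every continuous potential with
$\sup\phi-\inf\phi<\log q$. The expansion hypotheses (H1) and (H2) of
\cite{VV10} are not needed for this.
\end{example}

We make no claim about measures with zero entropy, nor about the number
of equilibrium states.

\section{Preliminary results}\label{s.prelim}

Until the end of Section~\ref{s.closing}, $r$ is finite, $f$ is fixed,
and $g$ denotes a map in a small $C^2$ neighborhood of $f$. To each
\emph{level} $j\ge1$ we associate the numbers
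\[
s=s_j=2^{-j},\qquad a=a_j=s_j^{r+2}\le s_j^4 .
\]
The letters $C$ and $c$ denote positive constants that do not depend on
the level, on the length of orbits, or on $g$.

\subsection{Local perturbations}

\begin{lemma}\label{l.local}
Let $y\in M$ and let $\rho>0$ be small.
\begin{enumerate}
\item For each $w\in\R^d$ with $\|w\|\le\rho^2$ there is an admissible
$\psi_{y,\rho,w}$, supported in $B(y,4\rho)$, which on $B(y,3\rho)$ is
the translation by $w$ in a chart depending only on $y$. It is the
time-one map of a vector field, linear in $w$, with $C^k$ norm at most
$C_k\|w\|\rho^{-k}$.
\item Let $\Theta$ be a linear map of $T_yM$ close to the identity and
preserving the given form, if any. There is an admissible $\psi$,
supported in $B(y,4\rho)$, with $\psi(y)=y$, $D\psi(y)=\Theta$, and at
$C^r$ distance at most $C\|\Theta-I\|\rho^{1-r}$ from the identity.
\end{enumerate}
\end{lemma}

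\begin{proof}
Use a finite atlas in which the given form is standard. Take a bump
function equal to $1$ on $B(y,7\rho/2)$, supported in $B(y,4\rho)$, and
with $C^k$ norm $O(\rho^{-k})$. In the general case, multiply it by the
constant field $w$, or by the linear field $(\log\Theta)(x-y)$. In the
conservative cases, multiply it instead by a primitive of that field: a
$(d-2)$-form or a Hamiltonian, with coefficients homogeneous in $x-y$
of degree one or two, respectively. The time-one maps have the required
properties.
\end{proof}

\subsection{Frames}

Fix $1\le u\le d$ and $0<10\vep\le\la\le1$. Write
$\R^d=\R^u\oplus\R^{cs}$, with the norm
$|v|=\max\{\|v^u\|,\|v^{cs}\|\}$. A \emph{model matrix} is a block
diagonal matrix $A=A^u\oplus A^{cs}$ with
\[
\|(A^u)^{-1}\|\le e^{-\la}\quad\text{and}\quad\|A^{cs}\|\le e^{\vep}.
\]
A \emph{frame} is a pair $X=(x,L)$, where $x\in M$ is its \emph{center}
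and $L:\R^d\to T_xM$ is a linear isomorphism. Its \emph{size} is
$\max\{\|L\|,\|L^{-1}\|\}$ and its chart is $\Phi_X(v)=\exp_x(Lv)$.

Fix a small $\de_0>0$. We say that $X$ is \emph{linked} to
$X'=(x',L')$ if $\dist(g(x),x')\le\de_0$. Then the \emph{transition
map} $F=\Phi_{X'}^{-1}\circ g\circ\Phi_X$ is defined on
$\{\|Lv\|\le2\de_0\}$. If both sizes are at most $\ell$ then
\begin{equation}\label{eq.C2}
\|DF\|\le C\ell^2\quad\text{and}\quad\|D^2F\|\le C\ell^3 .
\end{equation}

Frames are points of $\R^{2d}\times\R^{2d\times d}$. Hence there is a
constant $b=b(d,r)$ such that, for each large $j$, we can fix a set
$\cN_j$ of at most $s_j^{-b}$ frames and a Borel \emph{rounding} map
$X\mapsto[X]_j\in\cN_j$ that moves each frame of size at most $2^j$ by
at most $a_j^3$. The chain rule gives:
\begin{itemize}
\item[(R)] Let $X,X'$ have size at most $\ell\le2^j$, with
$\dist(g(x),x')\le\de_0/2$ and $j$ large. Rounding one or both of them,
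at levels $\ge j$, at most doubles their sizes and changes $F$ by at
most $C\ell^3a_j^3\le a_j^2$ in the $C^1$ norm on $\{\|Lv\|\le\de_0\}$.
\end{itemize}

We use the Oseledets--Pesin reduction theorem in the following form
\cite[Section~S.2]{KM95}. By Ruelle's inequality \cite{Ru78}, $u\ge1$
whenever the entropy is positive.

\begin{lemma}\label{l.Pesin}
Let $\mu$ be ergodic for $g$, with exactly $u$ positive exponents, all
larger than $2\la$, and let $\hat\mu$ be its lift to the natural
extension. There are a measurable frame $X(\hat x)=(x_0,L(\hat x))$ and
a measurable function $\ell(\hat x)$ bounding its size such that,
$\hat\mu$-almost everywhere,
$\ell(\hat g^{\pm1}\hat x)\le e^\vep\ell(\hat x)$ and
$L(\hat g\hat x)^{-1}Dg(x_0)L(\hat x)$ is a model matrix.
\end{lemma}

\subsection{Graph transform and linear equations}

A \emph{leaf} is the graph of a $1$-Lipschitz map $\R^u\to\R^{cs}$. Its
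\emph{foot} is the point where it meets $\R^{cs}$. Suppose $F$ is $C^1$
on the ball $\{|v|\le\rho\}$, with $\|DF-A\|\le\vep$ for some model
matrix $A$. The \emph{extension of $F$ from radius $\rho$} is
$\tilde F=A+(F-A)\circ\Pi$, where $\Pi$ retracts each of the two
factors radially onto its ball of radius $\rho$. Then $\tilde F=F$ on
the ball, and $\tilde F-A$ is $\vep$-Lipschitz on $\R^d$.

\begin{lemma}\label{l.graph}
The map $\tilde F$ sends every leaf $\Gamma$ bijectively onto a leaf
$\Gamma'$. Let $p,p'$ be their feet, and let $v,v'\in\R^{cs}$ satisfy
$|v|\le\rho$ and $|F(v)-v'|\le\eta$. Then
\begin{align}
|p'-v'|&\le e^{3\vep}|p-v|+2\eta,\label{eq.forward}\\
|w^u|&\le e^{-\la/2}\big(|\tilde F(w)^u|+\vep|p-v|+\eta\big)
\quad\text{for all }w\in\Gamma.\label{eq.backward}
\end{align}
\end{lemma}

\begin{proof}
Take two points of $\Gamma$ at distance $\Delta$. The $u$-components of
their images differ by at least
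$(e^\la-\vep)\Delta\ge e^{\la/2}\Delta$, and the $cs$-components by at
most $(e^\vep+\vep)\Delta\le e^{\la/2}\Delta$. By the contraction
principle the image projects onto $\R^u$, and so it is a leaf. The
point $z=\tilde F(p)\in\Gamma'$ satisfies
\[
|z^u|\le\vep|p-v|+\eta\quad\text{and}\quad
|z^{cs}-v'|\le(e^\vep+\vep)|p-v|+\eta .
\]
Since $|p'-z^{cs}|\le|z^u|$, this gives \eqref{eq.forward}. The
expansion estimate for the points $w$ and $p$ gives
\eqref{eq.backward}.
\end{proof}

\begin{lemma}\label{l.linear}
Let $D_0,\dots,D_{n-1}$ be matrices, each within $\vep$ of a model
matrix. For any $q,\zeta_0,\dots,\zeta_{n-1}\in\R^d$, the problem
\[
\xi_{t+1}=D_t\xi_t+\zeta_t,\qquad\xi_n^u=q^u,\qquad\xi_0^{cs}=q^{cs}
\]
has a unique solution, and
$\max_t|\xi_t|\le e^{3\vep n}\max\{|q|,2\|\zeta\|_\infty/\vep\}$.
\end{lemma}

\begin{proof}
Given a solution, let $S=\max_te^{-3\vep t}|\xi_t|$. For $0\le t<n$,
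\begin{align*}
e^{-3\vep(t+1)}|\xi_{t+1}^{cs}|&\le
e^{-3\vep}(e^\vep+\vep)S+\|\zeta\|_\infty,\\
e^{-3\vep t}|\xi_t^u|&\le e^{-\la}(e^{3\vep}+\vep)S+\|\zeta\|_\infty .
\end{align*}
So $S\le\max\{|q|,e^{-\vep}S+\|\zeta\|_\infty\}$, which gives the bound
and uniqueness. Existence follows because the linear system is square.
\end{proof}

\subsection{Typical orbits}\label{ss.typical}

For $k\ge1$ and $\theta\in[0,1]^{2d}$, let $\cP_{k,\theta}$ be the
partition of $M$ by the half-open cubes of the grid
$\theta+2^{-k}\Z^{2d}$. Let $\mu$ be ergodic with $h_\mu(g)>0$. For
every $\theta$ we have $h_\mu(g,\cP_{k,\theta})\to h_\mu(g)$ as
$k\to\infty$ \cite[Theorem~8.3]{Wa82}. Integrating over $\theta$ shows
that, for almost every $\theta$ and all $k$, the measures of the
$t^{-2}$-neighborhoods of the walls of the grid are summable over
$t\ge1$. Fix such a partition $\cP$, with $h=h_\mu(g,\cP)>0$. Write
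$x_t=g^t(x)$. By the Borel--Cantelli lemma, for almost every $x$ and
all large $n$,
\begin{equation}\label{eq.walls}
B(x_t,n^{-2})\subset\cP(x_t)\quad\text{for all }0\le t\le n.
\end{equation}
The \emph{name} of $x$ on an interval $I$ is the word
$(\cP(x_t))_{t\in I}$. Let $e^R$, with $R\ge1$, be a Lipschitz constant
for $g$. The next two lemmas are variants of classical facts; compare
\cite{OW93}.

\begin{lemma}\label{l.names}
Let $\alpha>0$. Suppose that to each $n$, each interval
$I=[t,t+l)\subset[0,n)$ with $l\ge\alpha n$, and each word $\sigma$ of
length $t$, we assign a set $\cW(n,I,\sigma)$ of at most $e^{hl/2}$
words. Then, for almost every $x$, all large $n$ and all such $I$, the
name of $x$ on $I$ is not in $\cW(n,I,\sigma)$, where $\sigma$ is the
name of $x$ on $[0,t)$.
\end{lemma}

\begin{proof}
Let $\cP^t=\bigvee_{i=0}^{t-1}g^{-i}\cP$, and let $G_n$ be the set
where $|\log\mu(\cP^t(x))+ht|\le h\alpha n/8$ for all $t\le n$. By the
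Shannon--McMillan--Breiman theorem, almost every point is in $G_n$ for
all large $n$. At most $e^{ht+h\alpha n/8}$ atoms of $\cP^t$ meet
$G_n$. So the points of $G_n$ for which the conclusion fails on a given
$I$ form a set of measure at most
\[
e^{ht+h\alpha n/8}\,e^{hl/2}\,e^{-h(t+l)+h\alpha n/8}\le
e^{-h\alpha n/4}.
\]
Sum over $I$ and $n$, and apply the Borel--Cantelli lemma.
\end{proof}

\begin{lemma}\label{l.returns}
Let $0<\alpha\le1$. For almost every $x$ and all large $n$, we have
$\dist(x_t,x_{t'})>e^{-\alpha n}$ whenever $0\le t<t'\le n$.
\end{lemma}

\begin{proof}
Let $l=\lfloor\alpha n/(2R)\rfloor$. If the inequality fails then, by
\eqref{eq.walls}, $\cP(x_{t+i})=\cP(x_{t'+i})$ for $0\le i<l$. Thus the
name on $[t',t'+l)$ is determined by $t$ and by the name on $[0,t')$.
Given the latter, there are at most $n$ possibilities. Apply
Lemma~\ref{l.names} with $2n$ in place of $n$.
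\end{proof}

\section{Random perturbations}\label{s.random}

In this section we define $\Psi_\om$ and show that, almost surely, an
abundance of orbit segments between two frames allows one to correct
errors in the direction $\R^{cs}$. No invariant measure is involved.

\subsection{The random diffeomorphism}

For each level $j$, fix a maximal $s$-separated set $\cS_j\subset M$,
whose elements we call \emph{sites}. Sites of different levels are
regarded as distinct. We have $\#\cS_j\le Cs^{-d}$. Every point is
within $s$ of some site, and within $6s$ of at most $C_0$ sites, where
$C_0$ depends only on $M$. Also, $\cS_j$ splits into a bounded number
of classes, in each of which the balls $B(y,4s)$ are disjoint.

Fix a large $j_*$. For $j\ge j_*$ and $y\in\cS_j$, let $\om_y$ be a
random vector in $\{w\in\R^d:\|w\|\le j^2\}$ with density proportional
to $e^{-\|w\|}$. These vectors are independent, and $\PP$ is their
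joint law. Let $\Psi_j$ be the composition, class by class in a fixed
order, of the maps $\psi_{y,s,a\om_y}$, $y\in\cS_j$, of
Lemma~\ref{l.local}. Define
\[
\Psi_\om=\lim_{i\to\infty}\Psi_{j_*}\circ\Psi_{j_*+1}\circ\dots\circ
\Psi_i\quad\text{and}\quad g_\om=f\circ\Psi_\om .
\]
Each $\Psi_j$ is a composition of a bounded number of time-one maps of
fields with $C^{r+1}$ norm at most $Cj^22^{-j}$. These bounds are
summable. So all partial compositions are uniformly $C^{r+1}$-close to
the identity, and the limit exists in $C^r$, uniformly in $\om$. If
$j_*$ is large then $\Psi_\om\in\mathcal V$, and $g_\om$ is in the
chosen neighborhood of $f$, for every $\om$.

\begin{lemma}\label{l.site}
Let $y\in\cS_j$ with $j$ large, and let $\om'$ be obtained from $\om$
by replacing $\om_y$ with $\om_y+\xi$.
\begin{enumerate}
\item The maps $g_\om$ and $g_{\om'}$ coincide outside $B(y,5s)$, and
their $C^1$ distance is at most $Cj^2a/s$.
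\item If $\|\om_y\|\le j^2-1$ and $z\in B(y,2s)$, then
$\xi\mapsto g_{\om'}(z)$ is $Ca$-Lipschitz on the unit ball, and the
image of $\{\|\xi\|\le1/2\}$ contains $B(g_\om(z),ca)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g_\om=P\circ\psi_{y,s,a\om_y}\circ P'$, where $P$ and $P'$ do
not depend on $\om_y$. The map $P'$ involves only levels $\ge j$, and
so it moves points by at most $Cj^2a<s$. Both $P$ and $P'$ are local
diffeomorphisms with uniform bounds on their $C^2$ norms and on the
inverses of their derivatives. Now apply Lemma~\ref{l.local}(1).
\end{proof}

\subsection{Chains}

A \emph{parameter} is a tuple $(u,\la,\vep,\beta,K)$, where
$1\le u\le d$ and $K\ge2$ are integers and $\la,\vep,\beta$ are
positive rationals such that
\[
10\vep\le\la\le1\quad\text{and}\quad10\vep K\le\beta\le\frac1{100d}.
\]
From now on, constants and the meaning of ``large $j$'' may depend on
the parameter. For a level $j$ we write $m=Kj$ and
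$j^+=\lfloor(1+\beta/r)j\rfloor\le2j$. Note that
$e^{3\vep m}\le s^{-\beta}$.

\begin{definition}
A \emph{chain} of level $j$ from $X$ to $Y$ is a sequence of frames
$X=X_0,\dots,X_m=Y$ of size at most $s^{-\beta}$, each linked to the
next, together with model matrices $A_t$ such that the transition maps
satisfy $\|DF_t(0)-A_t\|\le s$ for $0\le t<m$. The chain is
\emph{tight} if
\[
|F_t(0)|\le a^2\quad\text{and}\quad\|DF_t(0)-A_t\|\le a^2
\quad\text{for }0\le t<m.
\]
It \emph{steers} a vector $v\in\R^{cs}$ if there are
$v=v_0,v_1,\dots,v_m=0$ in $\R^{cs}$ such that
\[
|v_t|\le a\quad\text{and}\quad|F_t(v_t)-v_{t+1}|\le as^{10\beta}
\quad\text{for }0\le t<m.
\]
\end{definition}

Let $x_t$ be the center of $X_t$. The chain \emph{touches} a site
$y\in\cS_j$ at time $t<m$ if $\dist(x_t,y)\le6s$. A chain touches at
most $C_0m$ sites. All the conditions in the definition involve only
the restriction of $g$ to the balls $B(x_t,s)$, $t<m$. Hence, by
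Lemma~\ref{l.site}(1), \emph{they do not depend on $\om_y$ if the chain
does not touch $y$}.

A site $y\in\cS_j$ is \emph{available} for $(X,Y)$ if some tight chain
from $X$ to $Y$ touches $y$ at exactly one time $t$, and
$\dist(x_t,y)\le s$. We call such a chain a \emph{witness} for $y$.
The pair $(X,Y)$ is \emph{rich} if at least $s^{-13d\beta}$ sites are
available for it.

\begin{proposition}\label{p.steering}
For almost every $\om$, every parameter and every large $j$, the
following holds for $g_\om$. If $(X,Y)\in\cN_j\times\cN_{j^+}$ is rich,
then every $p\in\R^{cs}$ with $|p|\le as^{3\beta}$ is within
$as^{10\beta}$ of a vector that is steered by some chain of level $j$
from $X$ to $Y$.
\end{proposition}

We begin by changing the noise at a single site.

\begin{lemma}\label{l.onesite}
Let $j$ be large and let $v\in\R^{cs}$, $|v|\le as^{3\beta}$. Consider,
for $g_\om$, a witness for a site $y\in\cS_j$ with
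$\|\om_y\|\le j^2-1$. Then the unit ball around $\om_y$ contains a ball
of radius $s^{12\beta}$ such that, when $\om_y$ is replaced by any
point of it, the same frames form a chain that steers $v$.
\end{lemma}

\begin{proof}
Let $t_*$ be the time at which the witness touches $y$. Put $v_0=v$,
$v_{t+1}=A_tv_t$ for $t<t_*$, and $v_t=0$ for $t>t_*$. Then $|v_t|$ and
$|A_tv_t|$ are at most $as^{2\beta}$. By tightness and \eqref{eq.C2},
\[
|F_t(v_t)-A_tv_t|\le Cs^{-3\beta}a^2\le as^{10\beta}.
\]
So the required inequalities hold for $t\ne t_*$, and they do not
depend on $\om_y$.

The point $z=\Phi_{X_{t_*}}(v_{t_*})$ lies in $B(y,2s)$, and
$\dist(g_\om(z),x_{t_*+1})\le2as^\beta$. By Lemma~\ref{l.site}(2), some
$\xi_0$ with $\|\xi_0\|\le1/2$ gives $g_{\om'}(z)=x_{t_*+1}$. For
$\|\xi-\xi_0\|\le s^{12\beta}$, the new transition map $F'$ at time
$t_*$ satisfies
\[
|F'(v_{t_*})|\le Cas^{11\beta}\le as^{10\beta}\quad\text{and}\quad
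\|DF'(0)-A_{t_*}\|\le a^2+Cs^{-2\beta}j^2a/s\le s.\qedhere
\]
\end{proof}

\subsection{Resampling}

The witnesses depend on $\om$, and they may share sites. We recover
independence by exposing the noise outside a sparse random set.

\begin{proof}[Proof of Proposition~\ref{p.steering}]
There are countably many parameters, so we may fix one. Fix also a
large $j$, a pair $(X,Y)$, and $v\in\R^{cs}$ with
$|v|\le as^{3\beta}$. All chains below have level $j$ and go from $X$
to $Y$. Let $E$ be the event that $\|\om_y\|\le j^2-1$ for all
$y\in\cS_j$, the pair is rich, and no chain steers $v$. (The existence
of a chain with given properties defines the projection of a Borel set,
so the events we use are measurable.) We claim that
\begin{equation}\label{eq.claim}
\PP(E)\le\exp(-s^{-\beta/2}).
\end{equation}

Let $J\subset\cS_j$ be a random set, independent of $\om$, that
contains each site independently with probability
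$\vartheta=1/(2C_0m)$. Call $y\in J$ \emph{active} if
$\|\om_y\|\le j^2-1$ and $y$ has a witness that touches no other site
of $J$. Call $y\in J$ \emph{successful} if $v$ is steered by a chain
that touches no site of $J\setminus\{y\}$.

Condition on $J$ and on all coordinates of $\om$ outside $J$, including
those of the other levels. Whether $y\in J$ is active, or successful,
then depends on $\om_y$ alone. Let $U_y$ and $U'_y$ be the
corresponding sets of values of $\om_y$. By Lemma~\ref{l.onesite}, the
set $U'_y\cap B(w,1)$ has volume at least $cs^{12d\beta}$ for every
$w\in U_y$. Also, $\PP(\om_y\in B(w',1))$ is at most a constant times
the density of $\om_y$ at $w'$, whenever $\|w'\|\le j^2$. By Fubini's
theorem,
\[
cs^{12d\beta}\,\PP(U_y)\le\int_{U'_y}\PP\big(\om_y\in B(w',1)\big)\,dw'
\le C\,\PP(U'_y).
\]
Thus $\PP(U'_y)\ge\kappa\,\PP(U_y)$, where $\kappa=cs^{12d\beta}/C$. By
independence,
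\[
\mathbb E\prod_{y\in J}(1+\kappa1_{U_y})(1-1_{U'_y})
\le\prod_{y\in J}\big(1+\kappa\,\PP(U_y)-\PP(U'_y)\big)\le1 .
\]
Removing the conditioning, we find that for every $k>0$,
\begin{equation}\label{eq.active}
\PP(\text{at least $k$ sites are active and none is successful})
\le(1+\kappa)^{-k}.
\end{equation}

Now fix $\om\in E$ and let only $J$ vary. No site is successful. Choose
$k_0=\lceil s^{-13d\beta}\rceil$ available sites, and a witness for
each. Each of these sites is active with probability at least
$\vartheta(1-\vartheta)^{C_0m}\ge\vartheta/2$. The number of active
sites among them is at most $k_0$ and has mean at least
$\vartheta k_0/2$. So it is at least $\vartheta k_0/4$ with probability
at least $\vartheta/4$. Comparing with \eqref{eq.active},
\[
\PP(E)\le\frac4\vartheta\,(1+\kappa)^{-\vartheta k_0/4}.
\]
Since $\kappa\vartheta k_0\ge cs^{-d\beta}/j$, this proves
\eqref{eq.claim}.

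Let $(X,Y)$ range over $\cN_j\times\cN_{j^+}$, and $v$ over a maximal
$as^{10\beta}$-separated subset of the ball of radius $as^{3\beta}$ in
$\R^{cs}$. There are at most $Cs^{-3b-1}$ choices, so the bounds
\eqref{eq.claim} are summable over all choices and levels. The
probability that $\|\om_y\|>j^2-1$ for some $y\in\cS_j$ is at most
$Cs^{-d}e^{-j^2/2}$, which is summable as well. The Borel--Cantelli
lemma completes the proof.
\end{proof}

\section{Almost closed orbits}\label{s.loops}

Fix $\om$ as in Proposition~\ref{p.steering} and let $g=g_\om$. Fix an
ergodic measure $\mu$ of $g$ and $0<\ga<h_\mu(g)$. Given a parameter
and a level, we write $\chi=s^{\beta/r}$. Let $b'=b+3d^2$.

\begin{definition}
Suppose $j/\la<n$ and $e^{3\vep n}\le s^{-\beta}$. A \emph{loop} of
period $n$ and level $j$ is an $n$-periodic sequence of frames
$X_t=(x_t,L_t)$, each linked to the next, and of vectors $w_t$, such
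that:
\begin{itemize}
\item[(L1)] the frames have size at most $s^{-\beta}$,
$\|L_tw_t\|\le\de_0$, $X_0\in\cN_j$, and $w_0=0$;
\item[(L2)] $|F_t(w_t)-w_{t+1}|\le s^{3/2}$ for all $t$;
\item[(L3)] $D_t=DF_t(w_t)$ is within $\vep$ of a model matrix for all
$t$, and within $s$ of one for $0\le t\le j/\la$;
\item[(L4)] the points $z_t=\Phi_{X_t}(w_t)$ satisfy
$\dist(z_t,z_0)>3\chi$ for $0<t<n$.
\end{itemize}
\end{definition}

\begin{proposition}\label{p.loops}
There is a parameter such that, for some arbitrarily large $j$ and $n$,
there is a finite family $\cL$ of loops of period $n$ and level $j$
satisfying:
\begin{enumerate}
\item $s^{b'}\#\cL>e^{(h_\mu(g)-\ga)n}$;
\item any two loops of $\cL$ have $\dist(z_t,z'_t)>\chi$ for some $t$;
\item for each loop, $\frac1n\sum_{t=0}^{n-1}\de_{z_t}$ is within
$\ga/2$ of $\mu$.
\end{enumerate}
\end{proposition}

\subsection{Choice of constants}

Take $\cP$ as in Subsection~\ref{ss.typical}, with
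$h>h_\mu(g)-\ga/2$. Let $u$ be the number of positive exponents of
$\mu$, and let $\la\le1$ be a positive rational smaller than half of
each of them. Choose $\beta\le1/(100d)$ and $K\ge2$ with
\[
52d\beta R\le h/4\quad\text{and}\quad3b/K\le h/4 .
\]
Put $C_1=3Kr/\beta$ and $C_2=C_1+5/\la$. Choose $\de>0$ such that
\begin{equation}\label{eq.delta}
C_2\de<\frac14,\qquad\de(1+b'+C_2\log\#\cP)<\frac\ga2,\qquad
\de(2+C_2\diam M)<\frac\ga2 .
\end{equation}
Finally, choose a rational $\vep>0$ with
$10\vep\le\min\{\la,\beta\de\}$. This defines a parameter. For the rest
of this section $X_t=X(\hat g^t\hat x)$ denotes the frames given by
Lemma~\ref{l.Pesin} along an orbit $\hat x=(x_t)$.

\subsection{Typical segments are rich}

\begin{lemma}\label{l.rich}
For $\hat\mu$-almost every $\hat x$, every large $j$, and every $t\ge0$
with $t+m\le C_1j$, the pair $([X_t]_j,[X_{t+m}]_{j^+})$ is rich.
\end{lemma}

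\begin{proof}
For large $j$, the frames $X_i$ with $0\le i\le C_1j$ have size at most
$\ell(\hat x)e^{\beta j/10}\le s^{-\beta}/2$. By (R), the frames
$X_t,\dots,X_{t+m}$ form a tight chain after the two ends are rounded.
By Lemma~\ref{l.returns}, their centers are more than $12s$ apart. So
each of $x_t,\dots,x_{t+m-1}$ is within $2s$ of a site that is
available for the pair.

Let $l=\lfloor j/(3R)\rfloor$. The number $2se^{Rl}$ is exponentially
small in $j$. Hence, by \eqref{eq.walls}, if $\dist(x_i,y)\le2s$ then
$x_i$ and $y$ have the same name on $[0,l)$. Therefore the name on
$[t,t+m)$ is determined by a sequence of $\lceil m/l\rceil\le4KR$
available sites. Let $\cW_j$ be the set of words determined in this way
by all pairs in $\cN_j\times\cN_{j^+}$ that are not rich. Then
\[
\#\cW_j\le s^{-3b}\big(s^{-13d\beta}\big)^{4KR}
\le e^{3bj+52d\beta Rm}\le e^{hm/2}.
\]
By Lemma~\ref{l.names}, for large $j$ none of the names under
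consideration is in $\cW_j$.
\end{proof}

Fix $\ell_0$ with $\hat\mu(\ell\le\ell_0)>0$, and then a very large
level $j_0$, beyond which Proposition~\ref{p.steering} applies. We can
find a frame $Y_0$ and a set $G$ with $\hat\mu(G)>0$ on which:
\begin{itemize}
\item $\ell\le\ell_0$ and $[X_0]_{j_0}=Y_0$;
\item the conclusion of Lemma~\ref{l.rich} holds for all $j\ge j_0$;
\item for all $n$ larger than a uniform constant, \eqref{eq.walls}
holds, Lemma~\ref{l.returns} holds with $\alpha=\beta\de/(4r)$,
$\mu(\cP^n(x_0))\le e^{-(h-\de)n}$, and
$\frac1n\sum_{t=0}^{n-1}\de_{x_t}$ is within $\de$ of $\mu$.
\end{itemize}
By ergodicity, $G'=G\cap\hat g^{-n}(G)$ has measure at least
$\hat\mu(G)^2/2$ for infinitely many $n$. Fix a large such $n$.

Define $j_{k+1}=j_k^+$, $t_0=0$ and $t_{k+1}=t_k+Kj_k$. To shorten the
notation, write $\bar s_k=s_{j_k}$ and $\bar a_k=a_{j_k}$. Since
$j_{k+1}\ge(1+\beta/(2r))j_k$, we have $t_{k+1}\le C_1j_k$. Since
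$(r+2+3\beta)(1+\beta/r)\le r+2+8\beta$, we also have
\begin{equation}\label{eq.scales}
\bar a_k\bar s_k^{8\beta}\le\bar a_{k+1}\bar s_{k+1}^{3\beta}.
\end{equation}
Let $N$ be the largest index with $j_N\le\de n$. From now on $j=j_N$,
$s=\bar s_N$, $a=\bar a_N$ and $T=t_N$. Then $j>\de n/2$, and so
\begin{equation}\label{eq.final}
T\le C_1\de n,\qquad e^{3\vep n}\le s^{-\beta},\qquad
2\ell_0e^{\vep n}\le s^{-\beta},\qquad10\chi\le e^{-\alpha n}.
\end{equation}

\subsection{Steering an orbit}

Let $\hat x\in G'$ and $Y_k=[X_{t_k}]_{j_k}$. We construct an orbit of
$g$ indexed by $T\le t\le T+n$. It follows $x_T,\dots,x_n$, and is then
steered from $Y_0$ through $Y_1,Y_2,\dots$ back to $Y_N$. We choose the
frames successively, together with leaves $\Gamma_T=\R^u$ and
$\Gamma_{t+1}=\tilde F_t(\Gamma_t)$. Let $p_t$ be the foot of
$\Gamma_t$.

\smallskip\noindent\emph{The free part.}
At times $T,\dots,n$ we use the frames
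$Y_N,X_{T+1},\dots,X_{n-1},Y_0$. Recall that $[X_n]_{j_0}=Y_0$. By (R),
$F_t(0)=0$ and $DF_t(0)$ is a model matrix, up to errors at most $a^2$
for $t=T$ and at most $\bar a_0^2$ for $t=n-1$. The frames at times $t$
and $t+1$ have size at most $2\ell_0e^{\vep(n-t)}$. By \eqref{eq.C2},
$DF_t$ is within $\bar a_0^2+C\ell_0^3\bar s_0\le\vep$ of a model
matrix on the ball of radius $\rho_t=\bar s_0e^{-3\vep(n-t)}$. We
extend $F_t$ from this radius, and set $v_t=0$. Then \eqref{eq.forward}
gives
\[
|p_t|\le2e^{3\vep n}a^2\le a\quad\text{for }T\le t<n,
\qquad|p_n|\le a+2\bar a_0^2\le\bar a_0\bar s_0^{3\beta}.
\]

\smallskip\noindent\emph{The windows.}
Let $0\le k<N$. Suppose that the frame at time $n+t_k$ is $Y_k$ and
$|p_{n+t_k}|\le\bar a_k\bar s_k^{3\beta}$. The pair $(Y_k,Y_{k+1})$ is
rich. By Proposition~\ref{p.steering}, some chain from $Y_k$ to
$Y_{k+1}$ steers a vector within $\bar a_k\bar s_k^{10\beta}$ of
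$p_{n+t_k}$. We use its frames and its vectors $v_t$ on the $k$th
\emph{window} $n+t_k\le t\le n+t_{k+1}$. On the ball of radius
$\rho_t=\bar s_k$, the derivative $DF_t$ is within
$\bar s_k+C\bar s_k^{1-3\beta}\le\vep$ of a model matrix, and we extend
$F_t$ from this radius. By \eqref{eq.forward}, throughout the window
\[
|p_t-v_t|\le(2Kj_k+1)e^{3\vep Kj_k}\,\bar a_k\bar s_k^{10\beta}
\le\bar a_k\bar s_k^{8\beta}.
\]
The last vector of the chain is zero. So \eqref{eq.scales} gives
$|p_{n+t_{k+1}}|\le\bar a_{k+1}\bar s_{k+1}^{3\beta}$, and the
induction continues. At time $T+n$ the frame is $Y_N$ and
$|p_{T+n}|\le a$.

\smallskip\noindent\emph{The orbit.}
Let $w_{T+n}=p_{T+n}$, and define $w_t\in\Gamma_t$ by
$\tilde F_t(w_t)=w_{t+1}$. The term $\vep|p-v|+\eta$ in
\eqref{eq.backward} is at most $a$ for $t<n-1$, at most $\bar a_0$ for
$t=n-1$, and at most $\bar a_k$ in the $k$th window. We sum the
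resulting geometric series, using that $\bar a_k$ decreases and that
$|w_t|\le|w_t^u|+|p_t|$. As $j_0$ is large, we get
$|w_t|\le C\bar a_k\le\bar s_k^3$ in the $k$th window, and
\begin{equation}\label{eq.free}
|w_t|\le s^3+\bar s_0^3\,e^{-\la(n-t)/2}\quad\text{for }T\le t<n .
\end{equation}
In both cases $|w_t|\le\rho_t$. Therefore $F_t(w_t)=w_{t+1}$, and
$DF_t(w_t)$ is within $\vep$ of a model matrix. The corresponding points
$z_t\in M$ form an orbit of $g$, and they lie within $\de_0$ of the
centers of their frames.

Let $I$ be the set of integers in $[T,n-4\de n/\la]$, so that
$\#I\ge n-C_2\de n$. Since $e^{-2\de n}\le s^2$, it follows from
\eqref{eq.free} that
\begin{equation}\label{eq.tracking}
|w_t|\le s^2\quad\text{and}\quad\dist(z_t,x_t)\le s
\quad\text{for }t\in I .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p.loops}]
We first turn this orbit into a loop. By \eqref{eq.final}, the points
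$x_t$, $t\in I$, are more than $10\chi$ apart. So each $z_t$ with
$t\in[T,T+n)\setminus I$ is within $4\chi$ of at most one of them, and
there are fewer than $n/4$ such $z_t$. On the other hand, more than
$n/2$ integers $t_*$ are such that $I$ contains all the integers in
$[t_*-1,t_*+j/\la]$. Using also \eqref{eq.tracking}, we find such a
$t_*$ with
\[
\dist(z_t,x_{t_*})>4\chi\quad\text{for all }
t\in[T,T+n)\setminus\{t_*\}.
\]
Replace the frame at time $t_*$ by $[X_{t_*}]_j$ and the vector
$w_{t_*}$ by $0$. Replace $w_{T+n}$ by $w_T$, and extend the sequence
periodically. By (R), \eqref{eq.C2} and \eqref{eq.tracking}, this
creates jumps of size at most $Cs^{2-2\beta}\le s^{3/2}$, and
$DF_t(w_t)$ is within $Cs^{2-3\beta}\le s$ of a model matrix for
$t\in I$. The estimate \eqref{eq.tracking} remains true. Taking $t_*$
as the origin of time, we obtain a loop. It satisfies (3), because its
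empirical measure is within $s+C_2\de\diam M+\de<\ga/2$ of $\mu$.

The points of $G'$ have at least
$\frac12\hat\mu(G)^2e^{(h-\de)n}$ names on $[0,n)$. Select one point
for each name on $I$, and keep those with the most frequent value of
$t_*$. Let $\cL$ be the resulting family of loops. By \eqref{eq.walls}
and \eqref{eq.tracking}, any two of them are at distance at least
$n^{-2}-2s>\chi$ at some time. This is (2). Finally,
\[
s^{b'}\#\cL\ge e^{-b'\de n}\,\frac{\hat\mu(G)^2}{2n}\,e^{(h-\de)n}\,
(\#\cP)^{-C_2\de n},
\]
which gives (1) for large $n$, by \eqref{eq.delta}.
\end{proof}

\section{Proof of Theorem~\ref{t.closing}}\label{s.closing}

We may assume $\ga<h_\mu(g)$. Take the parameter and the family $\cL$
given by Proposition~\ref{p.loops}, with $j$ large.

\subsection{The perturbation}

We begin with the general and volume-preserving cases. For each loop,
solve the problem in Lemma~\ref{l.linear} with $\zeta=0$, and define
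matrices $U$, $V$, $B$ by
\[
\xi_0^u=Uq\quad\text{and}\quad\xi_n^{cs}=Vq^u+Bq^{cs}.
\]
We have $\max_t|\xi_t|\le s^{-\beta}|q|$, so $\|V\|$ and $\|B\|$ are at
most $s^{-\beta}$. By (L3),
$|\xi_t^u|\le e^{-\la}(|\xi_{t+1}^u|+s^{1-\beta}|q|)$ for
$0\le t\le j/\la$. Hence $\|U\|\le Cs^{1-\beta}$.

By the pigeonhole principle there is $\cL'\subset\cL$, with
$\#\cL'\ge s^{b'}\#\cL$, whose loops have the same initial frame
$X_0=(z_0,L_0)$ and whose matrices $B$ are within $s$ of one of them,
say $B_*$. Choose $\rho\in[1,1+s^{3\beta}]$ at distance at least
$s^{3\beta}/(2d+2)$ from the moduli of all eigenvalues of $B_*$. Put
\[
\tau=1/\rho,\qquad\tau'=\rho^{(d-u)/u},\qquad
\Theta=\tau'I\oplus\tau I .
\]
Then $L_0\Theta L_0^{-1}$ has determinant one and is $Cs^\beta$-close
to the identity. By Lemma~\ref{l.local}(2), it is the derivative at
$z_0$ of an admissible $\psi$ that fixes $z_0$ and is supported in
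$B(z_0,\chi)$. The $C^r$ distance from $\psi$ to the identity is at
most $Cs^\beta\chi^{1-r}=C\chi$, which tends to zero as $j\to\infty$.

Concatenate any bi-infinite sequence of loops of $\cL'$. Let $F'_t$,
$t\in\Z$, be the transition maps for $g\circ\psi$, on the balls of
radius $s$ around $w_t$, and let $D'_t=DF'_t(w_t)$. If $n$ does not
divide $t$ then $F'_t=F_t$, by (L4). If $n$ divides $t$ then
$F'_t(0)=F_t(0)$ and $D'_t=D_t\Theta$. In all cases
\begin{equation}\label{eq.newmaps}
|F'_t(w_t)-w_{t+1}|\le s^{3/2}\quad\text{and}\quad
\|D^2F'_t\|\le Cs^{-3\beta}.
\end{equation}

\begin{lemma}\label{l.inverse}
For every concatenation, the operator
$(\cD\xi)_t=\xi_{t+1}-D'_t\xi_t$ is invertible on
$\ell^\infty(\Z,\R^d)$, and $\|\cD^{-1}\|\le s^{-1/4}$.
\end{lemma}

\begin{proof}
By Cramer's rule, $\|(zI-\tau B_*)^{-1}\|\le Cs^{-4d\beta}$ on the
annulus $\big||z|-1\big|\le s^{3\beta}/(8d+8)$. By the Cauchy
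estimates, the norms of the Laurent coefficients of this function add
up to at most $Cs^{-(4d+3)\beta}$. Convolution with these coefficients
inverts the operator
\begin{equation}\label{eq.center}
(q_k^{cs})_k\longmapsto(q^{cs}_{k+1}-\tau B_*q_k^{cs})_k
\end{equation}
on bounded sequences.

Consider the equation $\cD\xi=\zeta$. For each $k\in\Z$, the finite
sequence $\Theta\xi_{kn},\xi_{kn+1},\dots,\xi_{kn+n}$ must solve the
problem in Lemma~\ref{l.linear} for the $k$th loop, with some boundary
data $q_k$. Conversely, such solutions fit together if and only if
\[
\tau'q_k^u-U_{k+1}q_{k+1}=\zeta'_k\quad\text{and}\quad
q_{k+1}^{cs}-\tau B_kq_k^{cs}-\tau V_kq_k^u=\zeta''_k
\]
for all $k$. Here $\zeta'_k$ and $\zeta''_k$ come from the solutions
with zero boundary data, and so they are bounded by
$Cs^{-\beta}\|\zeta\|_\infty$.

If we replace $U_k$ by $0$ and $B_k$ by $B_*$, the first equation
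determines $q^u$ and the second is solved by inverting
\eqref{eq.center}. So the modified system has an inverse of norm at
most $Cs^{-(4d+4)\beta}$. The actual system differs from it by an
operator of norm at most $Cs^{1-\beta}$, and is therefore invertible
with a bound of the same form. Using Lemma~\ref{l.linear} once more, we
find a unique bounded $\xi$, with
$\|\xi\|_\infty\le Cs^{-(4d+6)\beta}\|\zeta\|_\infty$. As
$(4d+6)\beta\le1/10$, the lemma follows.
\end{proof}

\subsection{The horseshoe}

The sequence $w_t+\xi_t$ is an orbit of the maps $F'_t$ if and only if
$\xi=\cD^{-1}Q(\xi)$, where
\[
Q(\xi)_t=F'_t(w_t+\xi_t)-w_{t+1}-D'_t\xi_t .
\]
By \eqref{eq.newmaps}, $\|Q(0)\|_\infty\le s^{3/2}$ and $Q$ is
$Cs^{1-3\beta}$-Lipschitz on the ball $\{\|\xi\|_\infty\le s\}$. Hence
$\cD^{-1}Q$ is a contraction of that ball, and it has a unique fixed
point there. In this way each element of $(\cL')^{\Z}$ determines an
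orbit of $g\circ\psi$ that stays within $Cs^{1-\beta}<\chi/2$ of the
points $z_t$ of the concatenated loops.

By uniqueness, this coding intertwines the shift with the $n$th iterate
of the natural extension. It is continuous, since a pointwise limit of
solutions is a solution. It is injective by
Proposition~\ref{p.loops}(2).

Along each of these orbits, the analogue of $\cD$ differs from $\cD$ by
at most $Cs^{1-3\beta}$, and so has an inverse of norm at most
$2s^{-1/4}$. Invertibility of such an operator on $\ell^\infty$ is
equivalent to an exponential dichotomy, with constants that depend only
on the norms of the operator and of its inverse
\cite[Theorem~7.6.5 and its proof]{Hen81}. Only finitely many charts
are involved, so these orbits form a uniformly hyperbolic set.

We have obtained a horseshoe with entropy
$\frac1n\log\#\cL'>h_\mu(g)-\ga$. By Proposition~\ref{p.loops}(3) and
the ergodic theorem, all its invariant probabilities are within
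$\ga/2+\chi<\ga$ of $\mu$. This proves part (1) of the theorem.

\subsection{The symplectic case}

Take a single loop. We apply the same contraction argument to the maps
$F_t$, $0\le t<n$, replacing $\cD^{-1}$ by the solution operator of
Lemma~\ref{l.linear} with $q=0$, whose norm is at most $Cs^{-\beta}$.
This gives an orbit $y_0,\dots,y_n$ of $g$ with
$\dist(y_t,z_t)\le Cs^{1-\beta}$. Since $z_n=z_0$,
Lemma~\ref{l.local}(1) provides an admissible $\psi$, supported in
$B(z_0,\chi)$, with $\psi(y_n)=y_0$. Its $C^r$ distance to the identity
is at most $Cs^{1-\beta}\chi^{-r}=Cs^{1-2\beta}$. By (L4), the points
$y_1,\dots,y_n$ form a periodic orbit of $g\circ\psi$. Its invariant
probability is at distance less than $\ga$ from $\mu$.

Matrices without the eigenvalue $1$ are dense in the symplectic group.
So an arbitrarily small further perturbation at $y_n$, given by
Lemma~\ref{l.local}(2), makes the orbit non-degenerate. The proof of
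Theorem~\ref{t.closing} is complete.\qed

\section{Proof of Theorems~\ref{t.main} and~\ref{t.conservative}}
\label{s.generic}

Now $2\le r\le\infty$, and $\cE$ denotes any of the three spaces.

\subsection{The residual set}

For a continuous map $g$ and an invariant probability $\nu$, let
\[
H_k(g,\nu)=\int_{[0,1]^{2d}}h_\nu(g,\cP_{k,\theta})\,d\theta .
\]
Then $H_k(g,\nu)\le h_\nu(g)$ and, by Fatou's lemma,
$H_k(g,\nu)\to h_\nu(g)$ as $k\to\infty$.

\begin{lemma}\label{l.usc}
If $g_i\to g$ uniformly and $\nu_i\to\nu$, with $\nu_i$ invariant under
$g_i$, then $\limsup_iH_k(g_i,\nu_i)\le H_k(g,\nu)$.
\end{lemma}

\begin{proof}
For almost every $\theta$, the walls of the grid have zero
$\nu$-measure. For such $\theta$ we argue as in the proof of
statistical stability in \cite{VV10}. For each $n$, the entropy of
$\bigvee_{t<n}g_i^{-t}\cP_{k,\theta}$ with respect to $\nu_i$ converges
to that of $\bigvee_{t<n}g^{-t}\cP_{k,\theta}$ with respect to $\nu$.
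Dividing by $n$ and taking the infimum gives
$\limsup_ih_{\nu_i}(g_i,\cP_{k,\theta})\le h_\nu(g,\cP_{k,\theta})$.
These quantities are uniformly bounded for fixed $k$, so we may
integrate.
\end{proof}

Fix a countable basis of open balls in the space of probabilities. For
a ball $\cO$ in this basis, $k\ge1$, and a rational $h>0$, define:
\begin{itemize}
\item $\cK(\cO,k,h)$, the set of continuous maps $g$ that have an
invariant probability $\nu\in\overline\cO$ with $H_k(g,\nu)\ge h$;
\item $\cH(\cO,h)$, the set of $C^1$ local diffeomorphisms that have a
horseshoe with entropy larger than $h$ and with all its invariant
probabilities in $\cO$.
\end{itemize}
In the symplectic case we define $\cH(\cO,h)$ instead by the existence
of a non-degenerate periodic orbit whose invariant probability is in
$\cO$. The sets $\cK$ are $C^0$-closed, by Lemma~\ref{l.usc}, and the
sets $\cH$ are $C^1$-open. So their intersections with $\cE$ have
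nowhere dense boundaries in $\cE$. Let $\cR$ be the complement of the
union of these boundaries. It is residual.

\begin{proposition}\label{p.generic}
Let $f\in\cR$, let $\mu\in\cO$ be ergodic for $f$, and let
$0<h<h_\mu(f)$ be rational. Then $f\in\cH(\cO,h)$.
\end{proposition}

\begin{proof}
It suffices to approximate $f$ in $\cE$ by elements of $\cH(\cO,h)$.
Choose a rational $h'>h$ and $k$ with $H_k(f,\mu)\ge h'$. Let
$\cB_i\ni\mu$ be balls of the basis whose diameters tend to zero. Then
$f\in\cK_i=\cK(\cB_i,k,h')$. As $f\in\cR$, it is an interior point of
$\cK_i\cap\cE$. Hence there are integers $r_i\ge2$ and positive numbers
$\eta_i\to0$ such that every element of $\cE$ at $C^{r_i}$ distance
less than $\eta_i$ from $f$ belongs to $\cK_i$. Here we take $r_i=r$ if
$r$ is finite, and $r_i\to\infty$ otherwise.

Theorem~\ref{t.closing}, in regularity $r_i$, gives a map
$g_i=f\circ\Psi$ with the closing property, at $C^{r_i}$ distance less
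than $\eta_i$ from $f$. Since $\Psi$ is a $C^{r_i}$ limit of admissible
diffeomorphisms, $g_i$ is a limit of elements of $\cK_i\cap\cE$, and so
$g_i\in\cK_i$. Thus there are $g_i$-invariant probabilities
$\nu_i\to\mu$ with $h_{\nu_i}(g_i)\ge h'$.

Let $\pi_i$ be the ergodic decomposition of $\nu_i$, regarded as a
probability on the space of measures. Any accumulation point of
$(\pi_i)$ is carried by the $f$-invariant measures and has barycenter
$\mu$. As $\mu$ is ergodic, it is the Dirac mass at $\mu$. Therefore
$\pi_i(\cO)\to1$. The entropy of $\nu_i$ is the average of the
entropies of its ergodic components, and these are uniformly bounded,
by Ruelle's inequality. So, for large $i$, the map $g_i$ has an ergodic
measure in $\cO$ with entropy larger than $h$.

By the closing property, $g_i\circ\psi\in\cH(\cO,h)$ for some
admissible $\psi$ such that $g_i\circ\psi$ is still at $C^{r_i}$
distance less than $\eta_i$ from $f$. Both conditions are open. So they
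remain true when $\Psi$ is replaced by a nearby admissible
diffeomorphism, and the resulting map belongs to $\cE$. These maps
converge to $f$ in $\cE$ as $i\to\infty$.
\end{proof}

Theorem~\ref{t.main} follows by taking $\cO$ small and $h$ close to
$h_\mu(f)$.

\begin{proof}[Proof of Theorem~\ref{t.conservative}]
The first assertion follows from Proposition~\ref{p.generic}, since
horseshoes contain periodic orbits. It implies that the support of
every ergodic measure with positive entropy is contained in the closure
of the periodic points. By Pesin's formula \cite{Pe77}, the entropy of
the volume is the integral of the sum of its positive exponents.
Together with Ruelle's inequality, this gives the same equality for
almost every ergodic component. So almost every point with a positive
exponent lies in the support of an ergodic measure with positive
entropy. If $f$ is partially hyperbolic, almost every point has a
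positive exponent.
\end{proof}

\subsection{Entropy and pressure}

\begin{proof}[Proof of Corollary~\ref{c.entropy}]
Part (1) follows from Theorem~\ref{t.main} and the variational
principle. Consider a horseshoe with period $n$ and $k$ symbols. The
full shift has ergodic measures of every entropy in $[0,\log k]$.
Averaging them over the first $n$ iterates of $\hat f$, and projecting
to $M$, gives ergodic measures of every entropy in
$[0,\frac1n\log k]$. Also, the horseshoe contains at least $k^l$
hyperbolic fixed points of $f^{nl}$. This proves (2) and (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.pressure}]
By (P), every ergodic $\mu$ for which $h_\mu(f)+\int\phi\,d\mu$ is
close enough to $\Ptop(f,\phi)$ has positive entropy. Fix such a $\mu$,
and let $(f_i,\phi_i)\to(f,\phi)$. By Theorem~\ref{t.main} and the
persistence of horseshoes, there are $\ga_i\to0$ such that, for large
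$i$, some horseshoe $\Lambda_i$ of $f_i$ $\ga_i$-approximates
$(f,\mu)$. All invariant probabilities of $\Lambda_i$ converge to
$\mu$. By the variational principle,
\[
\liminf_i\Ptop(f_i,\phi_i)\ge\liminf_i\Ptop(f_i\mid\Lambda_i,\phi_i)
\ge h_\mu(f)+\int\phi\,d\mu .
\]
If $\mu$ is an equilibrium state, this is the last assertion. Taking
the supremum over $\mu$ gives lower semicontinuity and, for the
constant sequence, the formula for the pressure.
\end{proof}

\end{document}
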